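\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\T}{{\bf T}}
\newcommand{\F}{{\bf F}}
\DeclareMathOperator{\Adj}{Adj}

\begin{document}
\title[Return exponents on finitely presented linear groups]{Return exponents of random walks on finitely presented linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a finitely presented linear group, with a fixed generating set, on which the return probabilities of symmetric random walks have order $\rho^nn^{-\alpha}$ for any prescribed real $\alpha\geq2$. The exponent depends continuously on the weights and is expressed through a topological pressure for Arnold's cat map. A second such group realizes every $\alpha\in[3/2,2)$.
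\end{abstract}

\keywords{Random walk on groups, local limit theorem, critical exponent, finitely presented group, free convolution, topological pressure}
\subjclass{Primary 60B15; secondary 20F69, 37D35, 46L54}

\maketitle

\section{Introduction}

\subsubsection*{Return probabilities on groups}
Let $\mu$ be a symmetric, finitely supported probability measure whose support generates a group $\Gamma$, and assume $\mu(e)>0$ to avoid parity issues. The return probabilities $\mu^{*n}(e)$ have an exponential rate $\rho$, the \textit{spectral radius}, which is smaller than one exactly when $\Gamma$ is not amenable \cite{Ke-59}. The local limit problem concerns the correction to this rate. We say that $\mu$ has \textit{exponent} $\alpha$ if
\begin{equation}
\label{eq:exponent}
     \mu^{*n}(e)\asymp\rho^nn^{-\alpha},\qquad n\geq1,
\end{equation}
meaning that the ratio of the two sides lies between two positive constants.

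The exponent is known for several families of groups. It is $D/2$ on a group of polynomial growth of degree $D$ \cite{Al-02}. It is $3/2$ on non-abelian free groups \cite{La-93}, on cocompact Fuchsian groups \cite{GoLa-13} and on all non-elementary hyperbolic groups \cite{Go-14}. Isotropic walks on affine buildings have half-integer exponents determined by the root system \cite{Pa-07}, as do walks with a density on semisimple Lie groups \cite{Bo-81}. Exponents add in direct products \cite{CaSo-87}.

Gerl \cite{Ge-81} conjectured that $\alpha$ depends only on the group. This was disproved by Cartwright \cite{Ca-88,Ca-89}: on $\Z^d*\Z^d$ with $d\geq5$, both $3/2$ and $d/2$ occur. Free products are studied further in \cite[Sec.~17]{Wo-00} and \cite{CaGi-12}, and relatively hyperbolic groups in \cite{DPT-22}. The work closest to ours is that of Dussaule, Peign\'e and Tapie \cite{DPT-23}, who found an exponent outside $\frac12\Z$. At the transition between the two regimes on $\Z^3*\Z^5$, they obtain $\alpha=5/3$.

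All these exponents are rational, and on each of these groups only finitely many have been found. This leaves open the basic question of \textit{which exponents can occur}. Can $\alpha$ be irrational? Can it move continuously with the weights? The question is most rigid for finitely presented groups and for linear groups, where one cannot impose new relations at each scale.

Irrational exponents are known in two neighboring settings. Varopoulos \cite{Va-96,Va-99} found them on non-unimodular Lie groups, where they come from exit times of cones. Grabowski \cite{Gr-10} found irrational Novikov--Shubin invariants for elements of the group ring of the lamplighter group; see also \cite{KoVi-16}. Neither result concerns the return probabilities of a finitely supported walk on a discrete group.

\subsubsection*{An overview of our results}
We show that \textit{every real number $\alpha\geq3/2$ is the exponent of a symmetric, finitely supported random walk on a finitely presented linear group}. Two explicit groups suffice, each with one fixed generating set. The first one, $\Gamma$, realizes all $\alpha\geq2$ (Theorem \ref{thm:main} and Corollary \ref{cor:all}). The free product $\Gamma*\Z$ realizes the remaining values (Theorem \ref{thm:free}). As a consequence, the exponents of \textit{simple} random walks on finitely presented linear groups are dense in $[2,\infty)$ (Corollary \ref{cor:simple}).

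The mechanism is the following. The group $\Gamma$ has an exponentially distorted central element $z$, and $\Gamma/\langle z\rangle$ is a free product. A long loop in the quotient is a tree-like arrangement of small loops, which accounts for a factor $n^{-3/2}$. Each small loop lifts to a power $z^k$. The length of a small loop has an exponential tail, but $k$ can be exponentially large in that length. Hence $k$ has a polynomial tail, whose index $\beta$ depends on the weights. When $\beta<2$, a sum of $n$ such terms vanishes with probability of order $n^{-1/\beta}$, so that $\alpha=3/2+1/\beta$. The main task is to estimate this tail up to constants.

\subsubsection*{Tools}
Fourier analysis in a central subgroup of an amalgam was used by Dykema \cite{Dy-04}; see also \cite{AER-26}. Turning a walk on a semidirect product into a Schr\"odinger operator is a standard device, used for instance in \cite{KoVi-16}. The origin of the polynomial tail is the same as in the Kesten--Goldie theory of perpetuities \cite{Ke-73,Go-91}, although we do not use that theory. Theorem \ref{thm:free} is deduced from Theorem \ref{thm:main} by the critical tuning of \cite{DPT-23}.

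\subsubsection*{Structure of the paper}
Section \ref{sec:statements} defines the group and states the results. Section \ref{sec:prelim} collects preliminary facts. In Section \ref{sec:central} we estimate the central coordinate of a loop, and in Section \ref{sec:return} we deduce the return probabilities. Appendix \ref{app:psi} contains the properties of the index $\beta$, and Appendix \ref{app:measures} proves two lemmas about measures on the line.

\section{Statement of the main results}
\label{sec:statements}

\subsubsection*{The group}
Let $M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda^{\pm1}$, where $\lambda=(3+\sqrt5)/2$. Let $e_1,e_2$ be the standard basis of $\Z^2$. The free group $\F$ on two letters $s,u$ acts on $\Z^2\times\Z$ by
\begin{equation*}
     s\cdot(v,k)=(Mv,k),\qquad u\cdot(v,k)=(v,k+\langle e_1,v\rangle).
\end{equation*}
Set $P=(\Z^2\times\Z)\rtimes\F$ and $a=(e_1,0)$, $b=(e_2,0)$, $z=(0,1)$. Thus $P$ is generated by $a,b,z,s,u$, subject to the relations saying that $z$ is central and
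\begin{equation*}
     ab=ba,\quad sas^{-1}=a^2b,\quad sbs^{-1}=ab,\quad uau^{-1}=az,\quad ubu^{-1}=b.
\end{equation*}
Our group is
\begin{equation*}
     \Gamma=\langle Q,t\mid tz=zt\rangle,\qquad\text{where } Q=P\times\Z^2.
\end{equation*}
It is finitely presented, $z$ is central, and $\Gamma/\langle z\rangle=(Q/\langle z\rangle)*\langle t\rangle$.

The group $\Gamma$ is also linear. Indeed, $P$ embeds in $(\Z^3\rtimes{\rm GL}_3(\Z))\times\F$, so $Q$ is linear over $\Z$, and the same argument applies to $Q/\langle z\rangle$. The quotient map and the retraction $t\mapsto e$ embed $\Gamma$ in $(\Gamma/\langle z\rangle)\times Q$. Finally, a free product of two finitely generated linear groups of characteristic zero is linear in characteristic zero \cite{Ni-40,We-73}. Hence $\Gamma$ and $\Gamma*\Z$ embed in some ${\rm GL}_N(\C)$.

\subsubsection*{The random walks}
Give weight $W=w$ to each of the four \textit{tree letters} $s^{\pm1},u^{\pm1}$, and weight $W=\eta$ to each of the four \textit{lattice letters} $a^{\pm1},b^{\pm1}$. The parameters range over the triangle
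\begin{equation*}
     \Omega=\{(w,\eta):w>0,\ \eta>0,\ 2\sqrt3\,w+4\eta<1\}.
\end{equation*}
Let $\nu$ be the uniform measure on $\{0,\pm e_1,\pm e_2\}\subset\Z^2$. Let $Y$ be the measure on $Q$ giving mass $W(x)\nu(y)$ to $(x,y)$, for each of the eight letters $x$ and each $y\in\Z^2$. We identify finitely supported measures with elements of the group algebra. For $\kappa>0$, set
\begin{equation}
\label{eq:mu}
     X=Y+\kappa(t+t^{-1}),\qquad\mu_{w,\eta,\kappa}=\frac12\Bigl(\delta_e+\frac{X}{\vert X\vert}\Bigr),
\end{equation}
where $\vert X\vert$ is the total mass. These are symmetric probability measures. Their support generates $\Gamma$ and does not depend on the parameters.

\subsubsection*{A function on the torus}
Identify $\F$ with its $4$-regular Cayley tree. The \textit{height} is the homomorphism $h:\F\to\Z$ with $h(s)=1$ and $h(u)=0$. For $\xi\in\T^2=\R^2/2\pi\Z^2$ and $x\in\F$, put
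\begin{equation*}
     V(\xi)=2\eta(\cos\xi_1+\cos\xi_2),\qquad r_\xi(x)=\frac{1}{1-V(M^{h(x)}\xi)}.
\end{equation*}
A nearest-neighbor path $p=(y_0,\ldots,y_n)$ in the tree receives the positive weight
\begin{equation*}
     [p]_\xi=w^n\prod_{i=0}^{n-1}r_\xi(y_i).
\end{equation*}
It is \textit{direct} if $y_i\neq y_n$ for all $i<n$. Let $\mathcal G$ be the set of $x\in\F$ of height $1$ whose reduced word does not begin with $s^{-1}$ and has all its proper prefixes at height at most $0$. A \textit{block} is a triple $(x,p,p')$, where $x\in\mathcal G$, $p$ is a direct path from $e$ to $x$, and $p'$ is a direct path from $x$ to $e$. Define
\begin{equation*}
     \psi(\xi)=\sum_{\text{blocks}}[p]_\xi[p']_\xi.
\end{equation*}
This function is positive and H\"older continuous (Lemma \ref{lem:psi}). With $\mathcal P$ denoting the topological pressure for the automorphism $M$ of $\T^2$, we set
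\begin{equation}
\label{eq:beta}
     \beta=\beta(w,\eta)=1-\frac{\mathcal P(2\log\psi)}{\log\lambda}.
\end{equation}

\subsubsection*{The exponents}

\begin{theorem}
\label{thm:main}
The function $\beta$ is continuous and maps $\Omega$ onto $(0,\infty)$. For each $(w,\eta)\in\Omega$ with $\beta\neq2$, there exists $\kappa>0$ such that $\mu_{w,\eta,\kappa}$ satisfies \eqref{eq:exponent} with
\begin{equation*}
     \alpha=\frac32+\frac{1}{\min(\beta,2)}.
\end{equation*}
\end{theorem}

The value of $\kappa$ is given by \eqref{eq:kappa} below. The next statement follows at once.

\begin{corollary}
\label{cor:all}
Every real $\alpha\geq2$ is the exponent of one of the measures \eqref{eq:mu} on the finitely presented linear group $\Gamma$.
\end{corollary}

\begin{theorem}
\label{thm:free}
The finitely presented linear group $\Gamma*\Z$ has a finite generating set such that every $\alpha\in[3/2,2)$ is the exponent of a symmetric probability measure with exactly this support.
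\end{theorem}

\begin{corollary}
\label{cor:simple}
For a dense set of $\alpha\in[2,\infty)$, there is a Cayley graph of a finitely presented linear group on which simple random walk returns at time $2n$ with probability of order $\rho^{2n}n^{-\alpha}$.
\end{corollary}

\subsubsection*{Further directions}
Our estimates hold up to multiplicative constants, and we do not prove that $\rho^{-n}n^\alpha\mu^{*n}(e)$ converges. The discrete scale $\lambda$ suggests that for $\beta<2$ it is asymptotically periodic in $\log n$. Also, Corollary \ref{cor:simple} does not single out a Cayley graph with an irrational exponent, since we do not know the arithmetic nature of \eqref{eq:beta} at a given parameter.

\section{Preliminary results}
\label{sec:prelim}

We write $f\lesssim g$ for $f\leq Cg$. The positive constants $c,C$ may depend on $(w,\eta)$, but never on $n,h,d,\xi,\theta,\delta$ or $R$. Integrals over tori are taken with respect to the normalized Haar measure. We put
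\begin{equation*}
     L=2\sqrt3\,w+4\eta<1,\qquad q=\frac{2\sqrt3\,w}{1-4\eta}<1.
\end{equation*}
The adjacency operator $\Adj$ of the tree has norm $2\sqrt3$ \cite{Ke-59}, and $r_\xi\leq(1-4\eta)^{-1}$. Therefore
\begin{equation}
\label{eq:closed}
     \sum_{p\text{ closed of length }n\text{, based at }x}[p]_\xi\leq q^n\qquad(x\in\F,\ \xi\in\T^2).
\end{equation}

\subsection{Words and loops}
Let $\sigma=\sigma_1\cdots\sigma_n$ be a word in the eight letters, with length $\vert\sigma\vert=n$ and weight $W(\sigma)=\prod_iW(\sigma_i)$. Let $x_i$ be the image of $\sigma_1\cdots\sigma_i$ in $\F$. The word is \textit{closed} if $x_n=e$. It then represents an element $(v(\sigma),k(\sigma))$ of $\Z^2\times\Z$. Viewing lattice letters as vectors, we have
\begin{equation}
\label{eq:vk}
     (v(\sigma),k(\sigma))=\sum_{i}x_i\cdot(\sigma_i,0),\qquad v(\sigma)=\sum_iM^{h(x_i)}\sigma_i,
\end{equation}
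where $i$ runs over the positions of the lattice letters. A \textit{loop} is a non-empty closed word with $v(\sigma)=0$. It represents $z^{k(\sigma)}$.

A \textit{line} is a coset $\ell=y\langle u\rangle$, seen as a bi-infinite path in the tree. Its vertices have a common height $h(\ell)$. Let $\pi_\ell(x)$ be the number of steps $u$ minus the number of steps $u^{-1}$ made along $\ell$ by any path from $e$ to $x$. For a loop $\sigma$, define
\begin{equation*}
     k_\ell(\sigma)=\sum_i\pi_\ell(x_i)\,\langle e_1,M^{h(x_i)-h(\ell)}\sigma_i\rangle,
\end{equation*}
again summing over lattice letters. This vanishes if $\sigma$ makes no step along $\ell$.

\begin{lemma}
\label{lem:lines}
Let $\sigma$ be a loop.
\begin{enumerate}[label=\rm(\alph*)]
\item One has $k(\sigma)=\sum_\ell k_\ell(\sigma)$.
\item The cyclic shift $\sigma'=\sigma_{j+1}\cdots\sigma_n\sigma_1\cdots\sigma_j$ is a loop, and $k_{x_j^{-1}\ell}(\sigma')=k_\ell(\sigma)$.
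\item Exchanging $u$ and $u^{-1}$ at all steps along a given line $\ell$ produces a loop of the same weight. The grouping of the $u^{\pm1}$-steps into lines is unchanged. The term $k_\ell$ changes sign, and the terms attached to the other groups are unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compute $x\cdot(v,0)$ by applying the letters of $x$ from right to left. A letter $u^{\pm1}$ along $\ell$ acts when the first component equals $M^{h(x)-h(\ell)}v$. So it adds $\pm\langle e_1,M^{h(x)-h(\ell)}v\rangle$ to the second component. Now use \eqref{eq:vk}.

(b) The shifted word is conjugate to $\sigma$, so it is a loop. The shift replaces $\pi_\ell(x_i)$ by $\pi_\ell(x_i)-\pi_\ell(x_j)$. The constant term contributes nothing because $v(\sigma)=0$.

(c) Let $y$ be the vertex of $\ell$ nearest to $e$. Send each reduced word $yu^jx'$, with $j\neq0$ and $x'$ not beginning with $u^{\pm1}$, to $yu^{-j}x'$, and fix all other vertices. This automorphism of the tree preserves heights, reverses $\ell$, and preserves the labels of all other edges. The new path is the image of the old one, and the claims follow.
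\end{proof}

\subsection{Pressure}
Let $\chi$ be H\"older continuous on $\T^2$. Then
\begin{equation}
\label{eq:bowen}
     \int_{\T^2}\exp\Bigl(\sum_{j=0}^{h-1}\chi(M^j\xi)\Bigr)d\xi\asymp\bigl(e^{\mathcal P(\chi)}/\lambda\bigr)^h,\qquad h\geq1.
\end{equation}
This is a classical consequence of the Gibbs property. For a Markov partition by parallelograms \cite{AdWe-70}, every cylinder of length $h$ has area $\asymp\lambda^{-h}$. The equilibrium state of $\chi$ gives it mass $\asymp\exp(\sum_{j<h}\chi(M^j\xi)-h\mathcal P(\chi))$, for any $\xi$ in the cylinder \cite[Thms~1.2 and~4.1]{Bo-75}. Summing over cylinders gives \eqref{eq:bowen}.

To apply this to $\psi$, let $\psi_d$ be the contribution to $\psi$ of the blocks whose two paths stay at heights in $[-d,d+1]$. The following lemma is proved in Appendix \ref{app:psi}.

\begin{lemma}
\label{lem:psi}
For all $d\geq0$, one has $c\leq\psi_d\leq\psi\leq C$ and $\psi-\psi_d\lesssim q^d$. The function $\psi$ is H\"older continuous in $\xi$, and jointly continuous in $(\xi,w,\eta)$.
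\end{lemma}

By \eqref{eq:beta} and \eqref{eq:bowen}, the products $\Pi_h(\xi)=\prod_{j=0}^{h-1}\psi(M^j\xi)$ satisfy
\begin{equation}
\label{eq:Pi}
     \int_{\T^2}\Pi_h(\xi)^2d\xi\asymp\lambda^{-\beta h}.
\end{equation}

\subsection{Free convolution and spectral edges}
The two lemmas below are proved in Appendix \ref{app:measures}. The first is an elementary case of subordination; compare \cite[Sec.~9]{Wo-00} and \cite{Bi-98}. The second is a standard Tauberian argument, as in \cite[Sec.~2.10]{BGT-87}.

Let $m$ be a probability measure with compact support in $(-\infty,\omega_0]$, and let $\kappa>0$. For $\omega>\omega_0$, set $I_j(\omega)=\int(\omega-x)^{-j}dm(x)$, $I=I_1$ and
\begin{equation*}
     H=\omega+\mathcal R(I),\qquad S=1-\frac{1}{\sqrt{1+4\kappa^2I^2}},\qquad\Phi=\frac{I_2}{I_1^2},
\end{equation*}
where $\mathcal R(y)=(\sqrt{1+4\kappa^2y^2}-1)/y$. The function $\mathcal R$ is the $R$-transform of the arcsine law on $[-2\kappa,2\kappa]$. Let $\widetilde m$ be the free additive convolution of $m$ with this law, and let $\widetilde I$ be its Cauchy transform.

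\begin{lemma}
\label{lem:sub}
One has $H'=1-S\Phi$, with $S'<0$ and $\Phi'=2(I_2^2-I_1I_3)/I_1^3\leq0$. In particular $H''>0$. Let $\omega_*=\inf\{\omega>\omega_0:H'(\omega)>0\}$ and $E_*=\inf H$. Then $\widetilde m$ is supported in $(-\infty,E_*]$, and
\begin{equation*}
     \widetilde I(H(\omega))=I(\omega),\qquad\omega>\omega_*.
\end{equation*}
\end{lemma}

\begin{lemma}
\label{lem:tauber}
Let $m$ be a probability measure with compact support in $(-\infty,E]$, and let $0<\alpha<j$. As $\delta\to0$, the estimates
\begin{equation*}
     m([E-\delta,E])\asymp\delta^\alpha\qquad\text{and}\qquad\int\frac{dm(x)}{(E+\delta-x)^j}\asymp\delta^{\alpha-j}
\end{equation*}
are equivalent. If $m$ is supported in $[0,E]$, they imply $\int x^ndm(x)\asymp E^nn^{-\alpha}$.
\end{lemma}

\section{The central coordinate of a loop}
\label{sec:central}

The aim of this section is to estimate
\begin{equation*}
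     D(\theta)=\sum_{\text{loops }\sigma}\frac{W(\sigma)}{\vert\sigma\vert}\bigl(1-\cos(\theta k(\sigma))\bigr).
\end{equation*}

\begin{proposition}
\label{prop:D}
If $\beta\neq2$, then $D(\theta)\asymp\vert\theta\vert^{\min(\beta,2)}$ for $\vert\theta\vert\leq\pi$.
\end{proposition}

The proof has three steps. We first compare two sums over paths in the tree with $\Pi_h$. We then deduce $\ell^2$ tail bounds for $v(\sigma)$. Finally we pass from $v(\sigma)$ to $k(\sigma)$.

\subsection{Paths reaching a given height}
Let $\mathcal C$ be a set of closed paths based at $e$. Let $g_{\mathcal C}(v)$ be the total weight of the closed words $\sigma$ with $v(\sigma)=v$ whose tree letters trace a path in $\mathcal C$. Such a word is obtained by inserting an arbitrary run of lattice letters at each visit of the path. Since $M$ is symmetric, \eqref{eq:vk} gives
\begin{equation}
\label{eq:fourier}
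     \sum_{v\in\Z^2}g_{\mathcal C}(v)e^{i\langle\xi,v\rangle}=r_\xi(e)\sum_{p\in\mathcal C}[p]_\xi.
\end{equation}
The series converge absolutely, by \eqref{eq:closed} at $\xi=0$. We use three choices of $\mathcal C$:
\begin{itemize}
\item all closed paths, for which we write $g$;
\item those staying at non-negative heights, for which we write $g_+$;
\item those staying at non-negative heights and reaching height $h\geq1$, for which we write $g_h$. In this case we denote \eqref{eq:fourier} by $A_h(\xi)$.
\end{itemize}

Let $V_\xi$ be multiplication by $V(M^{h(x)}\xi)$ on $\ell^2(\F)$. The symmetric operator $G_\xi=(1-w\Adj-V_\xi)^{-1}$ has norm at most $(1-L)^{-1}$, and its kernel is
\begin{equation*}
     G_\xi(x,y)=r_\xi(y)\sum_{p:x\to y}[p]_\xi.
\end{equation*}
Thus the Fourier transform of $g$ is $\widehat g(\xi)=G_\xi(e,e)$. For $h\in\Z$, set
\begin{equation*}
     B_h(\xi)=\sum_{x:\,h(x)=h}G_\xi(e,x)^2\leq(1-L)^{-2}.
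\end{equation*}

\begin{lemma}
\label{lem:AB}
For $h\geq1$, one has $B_h\lesssim\Pi_h\lesssim A_h$ on $\T^2$.
\end{lemma}

\begin{proof}
Let $f_\xi(x,y)$ be the total weight of the direct paths from $x$ to $y$. Then $G_\xi(x,y)=f_\xi(x,y)G_\xi(y,y)$, and $f_\xi$ is multiplicative along geodesics of the tree. Moreover $f_\xi(y,yx)=f_{M^{h(y)}\xi}(e,x)$, and likewise in the reverse direction. Put $F_\xi(x)=f_\xi(e,x)f_\xi(x,e)$, so that
\begin{equation*}
     \psi(\xi)=\sum_{x\in\mathcal G}F_\xi(x),\qquad G_\xi(e,x)^2\lesssim F_\xi(x).
\end{equation*}
Two direct paths $e\to x\to e$ form a closed path with a marked time. Hence \eqref{eq:closed} gives $\sum_{x\in\F}F_\xi(x)\leq\sum_n(n+1)q^n$.

Let $h(x)=h$. Cut the reduced word of $x$ at the first prefixes of heights $1,\ldots,h$. This gives $x=x^{(0)}x^{(1)}\cdots x^{(h-1)}x'$, where $x^{(j)}\in\mathcal G$ for $1\leq j\leq h-1$. Summing freely over $x^{(0)}$ and $x'$, we obtain $B_h(\xi)\lesssim\prod_{j=1}^{h-1}\psi(M^j\xi)\lesssim\Pi_h(\xi)$.

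For the second inequality, put $d_j=\min(j,h-2-j)$ for $0\leq j\leq h-2$. Choose a block $(x^{(j)},p_j,p_j')$ counted in $\psi_{d_j}$ for each such $j$. For $j=h-1$, take the shortest block, which has $x^{(h-1)}=s$. After translation, the paths
\begin{equation*}
     p_0,\ \ldots,\ p_{h-1},\ p'_{h-1},\ \ldots,\ p'_0
\end{equation*}
concatenate to a closed path. It stays at heights in $[0,h]$ and visits height $h$ exactly once, at the reduced word $x=x^{(0)}\cdots x^{(h-1)}$. This vertex determines the $x^{(j)}$, and successive first hitting times then determine the $p_j$ and $p_j'$. The construction is therefore injective, and
\begin{equation*}
     A_h(\xi)\gtrsim\prod_{j=0}^{h-2}\psi_{d_j}(M^j\xi).
\end{equation*}
By Lemma \ref{lem:psi}, $\psi_d/\psi\geq\max(c,1-Cq^d)$. Each value of $d$ occurs at most twice among the $d_j$, so the product is $\gtrsim\Pi_h(\xi)$.
\end{proof}

A closed path reaching height $h$ has length at least $2h$, so $A_h\lesssim q^{2h}$. Together with \eqref{eq:Pi}, this gives
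\begin{equation}
\label{eq:beta_low}
     \beta\geq\frac{4\log(1/q)}{\log\lambda}>0.
\end{equation}

\subsection{Tails of the lattice coordinate}

\begin{lemma}
\label{lem:upper}
If $\beta\neq2$, then for $0<\theta\leq\pi$,
\begin{equation*}
     \sum_{v}g(v)^2\min(1,\theta^2\vert v\vert^2)\lesssim\theta^{\min(\beta,2)}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $e_\pm$ be orthonormal eigenvectors of $M$ for the eigenvalues $\lambda^{\pm1}$. Take $0<\delta\leq\pi$ and $\xi'=\xi+\delta e_+$. Then $\vert V(M^h\xi')-V(M^h\xi)\vert\lesssim\min(1,\delta\lambda^h)$. The resolvent identity $G_{\xi'}-G_\xi=G_{\xi'}(V_{\xi'}-V_\xi)G_\xi$ and the Cauchy--Schwarz inequality give
\begin{equation*}
     \vert\widehat g(\xi')-\widehat g(\xi)\vert\lesssim\sum_{h\in\Z}\min(1,\delta\lambda^h)\sqrt{B_h(\xi)B_h(\xi')}.
\end{equation*}
The square root has $L^2(\T^2)$-norm at most $\Vert B_h\Vert_2$. This norm is bounded for $h\leq0$. For $h\geq1$ it is $\lesssim\lambda^{-\beta h/2}$, by Lemma \ref{lem:AB} and \eqref{eq:Pi}. Therefore
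\begin{equation*}
     \Vert\widehat g(\cdot+\delta e_+)-\widehat g\Vert_2\lesssim\delta+\sum_{h\geq1}\min(1,\delta\lambda^h)\lambda^{-\beta h/2}\lesssim\delta^{\min(\beta,2)/2}.
\end{equation*}
By Parseval's identity, $\sum_vg(v)^2(1-\cos(\delta\langle e_+,v\rangle))\lesssim\delta^{\min(\beta,2)}$. Average over $\delta\in(0,\theta]$ and use $1-y^{-1}\sin y\gtrsim\min(1,y^2)$. This proves the claim with $\langle e_+,v\rangle^2$ in place of $\vert v\vert^2$.

The rotation $O$ by $\pi/2$ satisfies $OM=M^{-1}O$. Exchanging $s$ with $s^{-1}$ and rotating the lattice letters thus shows that $g(Ov)=g(v)$. So the same bound holds with $e_-$, and we add the two bounds.
\end{proof}

\begin{lemma}
\label{lem:lower}
If $\beta<2$, there is $K>1$ such that for all $R\geq1$,
\begin{equation*}
     \sum_{v:\,R\leq\vert\langle e_1,Mv\rangle\vert\leq KR}g_+(v)^2\gtrsim R^{-\beta}.
\end{equation*}
\end{lemma}

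\begin{proof}
Parseval's identity, Lemma \ref{lem:AB} and \eqref{eq:Pi} give $\sum_vg_h(v)^2\gtrsim\lambda^{-\beta h}$. Clearly $g_+(v)\geq g_h(v)$. Inserting the letter $a$ just after the first arrival at height $h$ is an injective operation, so $g_+(v+M^he_1)\geq\eta g_h(v)$. Since $\langle e_1,M^{h+1}e_1\rangle\geq2c\lambda^h$, the linear form $\langle e_1,M\,\cdot\,\rangle$ has modulus at least $c\lambda^h$ at one of the points $v$ and $v+M^he_1$. Each point is obtained in this way from at most two values of $v$. Hence
\begin{equation*}
     \sum_{\vert\langle e_1,Mv\rangle\vert\geq c\lambda^h}g_+(v)^2\geq\frac{\eta^2}{2}\sum_vg_h(v)^2\gtrsim\lambda^{-\beta h}.
\end{equation*}
Choose the smallest $h\geq1$ with $c\lambda^h\geq R$. By Lemma \ref{lem:upper}, the terms with $\vert\langle e_1,Mv\rangle\vert>KR$ contribute at most $C(KR)^{-\beta}$. It remains to take $K$ large.
\end{proof}

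\subsection{From the lattice coordinate to the central one}

\begin{proof}[Proof of Proposition \ref{prop:D}]
We may assume $\theta>0$. By Lemma \ref{lem:lines}(c), the loops split into classes within which the weight is constant and the signs of the $k_\ell$ vary freely. Averaging over each class gives
\begin{equation}
\label{eq:signs}
     D(\theta)=\sum_{\text{loops }\sigma}\frac{W(\sigma)}{\vert\sigma\vert}\Bigl(1-\prod_\ell\cos(\theta k_\ell(\sigma))\Bigr).
\end{equation}
All terms of this sum are non-negative. Write $\ell_0=\langle u\rangle$.

\textit{Upper bound.} For numbers $c_\ell\in[-1,1]$, one has $1-\prod c_\ell\leq\sum(1-c_\ell)$. Bound the sum over lines by the corresponding sum over $u^{\pm1}$-steps, and shift each such step to the first position. By Lemma \ref{lem:lines}(b), this cancels the factor $1/\vert\sigma\vert$:
\begin{equation*}
     D(\theta)\leq\sum_{\text{loops with }\sigma_1=u^{\pm1}}W(\sigma)\bigl(1-\cos(\theta k_{\ell_0}(\sigma))\bigr).
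\end{equation*}
Such a loop is uniquely written as $u^{\varepsilon_1}\sigma^1\cdots u^{\varepsilon_j}\sigma^j$, where $j\geq2$, $\varepsilon_i=\pm1$, and the $\sigma^i$ are closed words making no step along $\ell_0$. With $v_i=v(\sigma^i)$, we have
\begin{equation*}
     \sum_iv_i=0,\qquad\vert k_{\ell_0}(\sigma)\vert=\Bigl\vert\sum_i(\varepsilon_1+\cdots+\varepsilon_i)\langle e_1,v_i\rangle\Bigr\vert\leq j^2\max_i\vert v_i\vert.
\end{equation*}
The second largest of the $\vert v_i\vert$ is at least $1/j$ times the largest. With $\varphi(v)=\min(1,\theta\vert v\vert)$, it follows that
\begin{equation*}
     1-\cos(\theta k_{\ell_0}(\sigma))\leq2j^5\sum_{i<i'}\varphi(v_i)\varphi(v_{i'}).
\end{equation*}
Let $Z$ be the total weight of the closed words making no step along $\ell_0$. Fix all the words except $\sigma^i$ and $\sigma^{i'}$. Then $v_i+v_{i'}$ is fixed, and the Cauchy--Schwarz inequality bounds the weighted sum of $\varphi(v_i)\varphi(v_{i'})$ by $\sum_vg(v)^2\varphi(v)^2$. Hence
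\begin{equation*}
     D(\theta)\leq\sum_{j\geq2}2j^7(2w)^jZ^{j-2}\sum_vg(v)^2\varphi(v)^2.
\end{equation*}
The total weight of all closed words is $\sum_{j\text{ even}}\binom{j}{j/2}w^jZ^{j+1}$, and it is finite throughout $\Omega$. So $2wZ\leq1$ on $\Omega$. This inequality is strict, because $2wZ$ increases strictly with $w$ and $\Omega$ is open. The series in $j$ therefore converges, and Lemma \ref{lem:upper} gives the upper bound.

\textit{Lower bound.} The loop $uau^{-1}a^{-1}$ shows that $D(\theta)\gtrsim\theta^2$. It thus suffices to treat $\beta<2$ and $\theta\leq1/K$. Consider the loops
\begin{equation*}
     \sigma=u\,s\sigma's^{-1}\,u^{-1}\,s\sigma''s^{-1},
\end{equation*}
where $\sigma'$ and $\sigma''$ are closed words staying at non-negative heights, with $v(\sigma')=-v(\sigma'')=v$. They satisfy $k_{\ell_0}(\sigma)=\langle e_1,Mv\rangle$. Their total weight is $w^6g_+(v)^2$, since $g_+$ is even.

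In each of these loops, exactly one letter $u$ and one letter $u^{-1}$ are read at the minimal height. Hence all the cyclic shifts of all these loops are distinct. By \eqref{eq:signs} and Lemma \ref{lem:lines}(b),
\begin{equation*}
     D(\theta)\geq w^6\sum_vg_+(v)^2\bigl(1-\vert\cos(\theta\langle e_1,Mv\rangle)\vert\bigr).
\end{equation*}
Apply Lemma \ref{lem:lower} with $R=1/(K\theta)$. On its range of summation, the last factor is at least $1-\cos(1/K)$. Thus $D(\theta)\gtrsim\theta^\beta$.
\end{proof}

\section{Return probabilities}
\label{sec:return}

\subsection{Decomposition along the center}
For $\theta\in[-\pi,\pi]$, let $\tau_\theta(z^k)=e^{ik\theta}$, and let $\tau_\theta(x)=0$ for $x\notin\langle z\rangle$. This defines a tracial state on $\C[\Gamma]$. The average of $\tau_\theta$ over $\theta$ is the canonical trace, that is, the coefficient of $e$. For self-adjoint $T\in\C[\Gamma]$, let $m_T^\theta$ and $m_T$ be its spectral measures for $\tau_\theta$ and for the canonical trace. Then $m_T$ is the average of the $m^\theta_T$.

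The algebras $\C[Q]$ and $\C[\langle t\rangle]$ are free with respect to $\tau_\theta$. Indeed, $z$ acts as the scalar $e^{i\theta}$ under $\tau_\theta$. A centered element of $\C[Q]$ may therefore be replaced by its part supported on $Q\setminus\langle z\rangle$. An alternating product of elements of $Q\setminus\langle z\rangle$ and non-zero powers of $t$ is non-trivial in $\Gamma/\langle z\rangle$, so $\tau_\theta$ vanishes on it. Consequently, $m_X^\theta$ is the free convolution of $m_Y^\theta$ with the arcsine law on $[-2\kappa,2\kappa]$.

For $n\geq1$,
\begin{equation}
\label{eq:moments}
     \tau_\theta(Y^n)=\nu^{*n}(0)\sum_{\text{loops of length }n}W(\sigma)\cos(\theta k(\sigma)).
\end{equation}
The closed words of length $n$ have total weight $(w\Adj+4\eta)^n(e,e)\leq L^n$. So $m^\theta_Y$ is supported in $[-L,L]$. We apply Lemma \ref{lem:sub} to $m_Y^\theta$ with $\omega_0=L$, and denote the associated objects by $I^\theta,H^\theta,S^\theta,\Phi^\theta$ and $E_\theta=\inf H^\theta$.

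The measure $m_Y^0$ has positive variance, hence $\Phi^0(1)>1$. As $\kappa$ goes from $0$ to $\infty$, $S^0(1)$ increases from $0$ to $1$. We fix the unique $\kappa$ such that
\begin{equation}
\label{eq:kappa}
     S^0(1)\Phi^0(1)=1.
\end{equation}
Then $H^0$ has a non-degenerate minimum at $\omega=1$.

\begin{proposition}
\label{prop:edge}
Assume $\beta\neq2$ and let $\alpha=3/2+1/\min(\beta,2)$. Then $m_X$ is supported in $(-\infty,E_0]$, and $m_X([E_0-\delta,E_0])\asymp\delta^\alpha$ as $\delta\to0$.
\end{proposition}

\begin{proof}
Put $\Delta_n=\tau_0(Y^n)-\tau_\theta(Y^n)\in[0,2L^n]$ and $\Delta=\sum_n\Delta_n$. The local limit theorem on $\Z^2$ gives $\nu^{*n}(0)\asymp1/n$; this is the only role of the factor $\Z^2$ in $Q$. By \eqref{eq:moments} and Proposition \ref{prop:D},
\begin{equation}
\label{eq:Delta}
     \Delta\asymp D(\theta)\asymp\vert\theta\vert^{\min(\beta,2)}.
\end{equation}
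We have $(I^0-I^\theta)(\omega)=\sum_n\Delta_n\omega^{-n-1}$ and $\Delta_n\leq(2L^n\Delta)^{1/2}$. Hence, on a fixed complex neighborhood of $1$,
\begin{equation}
\label{eq:close}
     (I^0-I^\theta)(1)=\Delta,\qquad\vert I^0-I^\theta\vert+\vert(I^0-I^\theta)'\vert\lesssim\Delta^{1/2}.
\end{equation}

\textit{Position of the edge.} The derivative $\mathcal R'$ is bounded above and below by positive constants on compact subsets of $(0,\infty)$. Thus, for every $\theta$,
\begin{equation}
\label{eq:E_up}
     E_\theta\leq H^\theta(1)\leq E_0-c\Delta.
\end{equation}
By Lemma \ref{lem:sub}, this proves the assertion on the support.

By \eqref{eq:close}, $H^\theta\to H^0$ uniformly on a complex neighborhood of $1$ as $\theta\to0$. So for small $\theta$, the convex function $H^\theta$ has its minimum at a point $\omega_\theta$ close to $1$. For real $\omega$ near $1$, \eqref{eq:close} gives
\begin{equation*}
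     H^\theta(\omega)\geq E_0+c(\omega-1)^2-C\Delta-C\vert\omega-1\vert\Delta^{1/2}\geq E_0-C'\Delta.
\end{equation*}
With \eqref{eq:Delta} and \eqref{eq:E_up}, we conclude that for small $\theta$,
\begin{equation}
\label{eq:E}
     E_0-E_\theta\asymp\vert\theta\vert^{\min(\beta,2)}.
\end{equation}

\textit{Shape of the edge.} Write $H^\theta(\omega)=E_\theta+(\omega-\omega_\theta)^2U^\theta(\omega)$. The analytic functions $U^\theta$ converge uniformly near $1$ to $U^0$, and $U^0(1)>0$. Thus $(\omega-\omega_\theta)\sqrt{U^\theta(\omega)}$ is a conformal coordinate on a neighborhood of $1$ which does not depend on the small parameter $\theta$. By Lemma \ref{lem:sub},
\begin{equation*}
     \int\frac{dm_X^\theta(x)}{E-x}=\Psi^\theta\bigl(\sqrt{E-E_\theta}\bigr)
\end{equation*}
for $0<E-E_\theta<c$. Here $\Psi^\theta$ is analytic and uniformly bounded on a fixed disc around $0$, and
\begin{equation*}
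     (\Psi^\theta)'(0)=(I^\theta)'(\omega_\theta)/\sqrt{U^\theta(\omega_\theta)}\leq-c.
\end{equation*}
Fix an integer $j>\alpha$ and differentiate $j-1$ times in $E$. The square-root term contributes the order $(E-E_\theta)^{3/2-j}$, and all other terms together contribute $O((E-E_\theta)^{2-j})$. Therefore
\begin{equation*}
     \int\frac{dm_X^\theta(x)}{(E-x)^j}\asymp(E-E_\theta)^{3/2-j},
\end{equation*}
uniformly for small $\theta$ and small $E-E_\theta>0$.

\textit{Integration over $\theta$.} Take $E=E_0+\delta$ and fix a small $\theta_0>0$. By \eqref{eq:Delta} and \eqref{eq:E_up}, the range $\vert\theta\vert>\theta_0$ gives a bounded contribution. By \eqref{eq:E}, as $\delta\to0$,
\begin{equation*}
     \int\frac{dm_X(x)}{(E_0+\delta-x)^j}\asymp\int_0^{\theta_0}\bigl(\delta+\theta^{\min(\beta,2)}\bigr)^{3/2-j}d\theta\asymp\delta^{\alpha-j}.
\end{equation*}
Lemma \ref{lem:tauber} concludes the proof.
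\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertions about $\beta$ are Lemma \ref{lem:range} in Appendix \ref{app:psi}. Let $\mu=\mu_{w,\eta,\kappa}$, with $\kappa$ given by \eqref{eq:kappa}. The measure $m_\mu$ is the image of $m_X$ under $x\mapsto\frac12(1+x/\vert X\vert)$. By Proposition \ref{prop:edge}, it is supported in $[0,\rho]$, where $\rho=\frac12(1+E_0/\vert X\vert)$, and
\begin{equation}
\label{eq:edge_mu}
     m_\mu([\rho-\delta,\rho])\asymp\delta^\alpha.
\end{equation}
Since $\mu^{*n}(e)=\int x^ndm_\mu(x)$, Lemma \ref{lem:tauber} gives \eqref{eq:exponent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $\alpha_0\in(2,3)$, and let $\mu$ be one of the measures \eqref{eq:mu} satisfying \eqref{eq:edge_mu} with exponent $\alpha_0$. Let $t_1$ generate the free factor $\Z$, and put $X_1=\mu+\kappa_1(t_1+t_1^{-1})$. Its spectral measure is the free convolution of $m_\mu$ with an arcsine law. We apply Lemma \ref{lem:sub} with $m=m_\mu$, $\omega_0=\rho$ and $\kappa=\kappa_1$.

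Since $\alpha_0>2$, the functions $I_1$ and $I_2$ are finite at $\rho$, and $\Phi(\rho)>1$. Moreover $I_3(\rho+\delta)\asymp\delta^{\alpha_0-3}$ by Lemma \ref{lem:tauber}. So $S'$ is bounded near $\rho$, while $-\Phi'(\rho+\delta)\asymp\delta^{\alpha_0-3}$. Choose $\kappa_1$ such that $S(\rho)\Phi(\rho)=1$. Then $\omega_*=\rho$, and integrating $H''=-S'\Phi-S\Phi'$ gives
\begin{equation*}
     H'(\rho+\delta)\asymp\delta^{\alpha_0-2},\qquad H(\rho+\delta)-E_*\asymp\delta^{\alpha_0-1}.
\end{equation*}
Differentiating the identity of Lemma \ref{lem:sub}, we find for $E=H(\omega)$ close to $E_*$ that
\begin{equation}
\label{eq:critical}
     \int\frac{dm_{X_1}(x)}{(E-x)^2}=\frac{I_2(\omega)}{H'(\omega)}\asymp(E-E_*)^{\alpha-2},
\end{equation}
with $\alpha=\alpha_0/(\alpha_0-1)$. This $\alpha$ runs through $(3/2,2)$.

For a larger $\kappa_1$, the function $H$ has a non-degenerate minimum at $\omega_*>\rho$. Then $H'(\omega)\asymp(E-E_*)^{1/2}$, and \eqref{eq:critical} holds with $\alpha=3/2$. In both cases, Lemma \ref{lem:tauber} shows that $\frac12(\delta_e+X_1/\vert X_1\vert)$ has exponent $\alpha$.
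\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
Fix a rational ratio $\eta/w$, so that $Y/w$ is fixed. By scaling, \eqref{eq:kappa} says that $S\Phi=1$ at $\omega=1/w$ for the measure $m^0_{Y/w}$ and the parameter $\kappa/w$. The product $S\Phi$ decreases strictly with $\omega$ and increases strictly with the parameter. Hence $\kappa/w$ is a continuous, strictly monotone function of $w$, and it is rational for a dense set of $w$. So $\mu=\mu_{w,\eta,\kappa}$ has rational weights for a dense subset of $\Omega$. By Theorem \ref{thm:main}, the corresponding exponents are dense in $[2,\infty)$.

Write such a measure as $\mu(x)=n_x/N$, with integers $n_x$. In a large finite group $\Lambda=(\Z/2\Z)^r$, choose sets $\Lambda_x=\Lambda_{x^{-1}}$ of $n_x$ non-zero elements. The finite symmetric set $\{(x,y):y\in\Lambda_x\}$ generates a subgroup of finite index in $\Gamma\times\Lambda$, which is finitely presented and linear. The uniform measure $\mu_1$ on this set projects to $\mu$. Since $\mu_1^{*2n}(e)=\Vert\mu_1^{*n}\Vert_2^2$, and similarly for $\mu$, the Cauchy--Schwarz inequality on each fiber gives
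\begin{equation*}
     \vert\Lambda\vert^{-1}\mu^{*2n}(e)\leq\mu_1^{*2n}(e)\leq\mu^{*2n}(e).\qedhere
\end{equation*}
\end{proof}

\appendix

\section{Regularity of $\psi$ and range of $\beta$}
\label{app:psi}

\begin{proof}[Proof of Lemma \ref{lem:psi}]
The shortest block is counted in $\psi_0$ and has weight at least $w^2(1+4\eta)^{-2}$. A block is determined by a closed path with a marked time. By \eqref{eq:closed}, the blocks of total length $n$ thus weigh at most $(n+1)q^n$. This gives the upper bound on $\psi$, and joint continuity by locally uniform convergence. A block not counted in $\psi_d$ has length at least $2d+2$, whence $\psi-\psi_d\lesssim q^d$.

At heights in $[-d,d+1]$, the function $\xi\mapsto\log r_\xi(x)$ is $C\lambda^d$-Lipschitz. So $\psi_d$ has Lipschitz constant at most $C\lambda^d\sum_nn(n+1)q^n$. Therefore
\begin{equation*}
     \vert\psi(\xi)-\psi(\xi')\vert\lesssim q^d+\lambda^d\vert\xi-\xi'\vert
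\end{equation*}
for every $d\geq0$. Optimizing over $d$ gives H\"older continuity.
\end{proof}

\begin{lemma}
\label{lem:range}
The function $\beta$ is continuous and maps $\Omega$ onto $(0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Pi}, changing $\log\psi$ by at most $\varepsilon$ changes $\beta$ by at most $2\varepsilon/\log\lambda$. Continuity thus follows from Lemma \ref{lem:psi}. By \eqref{eq:beta_low}, $\beta$ is positive and tends to infinity as $w\to0$. Since $\Omega$ is connected, it remains to prove that $\inf\beta=0$.

Let $\psi^*(w)$ be the sum defining $\psi$ when $r_\xi$ is replaced by $1$. Then $\psi\geq\psi^*(w/(1+4\eta))$, and \eqref{eq:Pi} gives
\begin{equation*}
     \lambda^{-\beta}\geq\psi^*\bigl(w/(1+4\eta)\bigr)^2.
\end{equation*}
Let $(w,\eta)$ tend to $(w_c,0)$ within $\Omega$, where $w_c=1/(2\sqrt3)$. By monotone convergence, it suffices to show that $\psi^*(w_c)=1$.

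When $r_\xi$ is replaced by $1$, the weight $f$ of the direct paths between two neighbors is the smallest positive solution of $f=w+3wf^2$. At $w_c$ it equals $1/\sqrt3$. Hence $\psi^*(w_c)=\sum_{x\in\mathcal G}3^{-\vert x\vert}$, where $\vert x\vert$ is the reduced length. This is the probability that a non-backtracking walk on the tree, whose first step is uniform in $\{s,u,u^{-1}\}$, ever reaches height $1$. Once the horizontal steps are erased, the height moves by $\pm1$ and keeps its direction with probability $2/3$. Its successive up-runs and down-runs are independent and have the same geometric law. Observed at every second turn, the height is therefore a symmetric non-degenerate random walk. It is almost surely unbounded above, so $\psi^*(w_c)=1$.
\end{proof}

\section{Subordination and a Tauberian lemma}
\label{app:measures}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
One checks that $y^2\mathcal R'(y)=1-(1+4\kappa^2y^2)^{-1/2}$. Since $I_j'=-jI_{j+1}$, the formulas for $H'$ and $\Phi'$ follow. We have $S'<0$ because $I$ is positive and $I'<0$, and $\Phi'\leq0$ by the Cauchy--Schwarz inequality. Also $H'\to1$ at infinity. So $H$ is an analytic diffeomorphism from $(\omega_*,\infty)$ onto $(E_*,\infty)$.

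The $R$-transform is additive under free convolution \cite{Vo-86}, which means that $\widetilde I(H(\omega))=I(\omega)$ for large $\omega$. Let $E'$ be the maximum of the support of $\widetilde m$, and suppose that $E'>E_*$. Then $I\circ H^{-1}$ agrees with $\widetilde I$ on $(E',\infty)$. It extends $\widetilde I$ analytically across $E'$, with real values on the real axis. By Stieltjes inversion, $\widetilde m$ has no mass near $E'$, which is a contradiction. So $E'\leq E_*$, and the identity extends to all $\omega>\omega_*$ by analyticity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tauber}]
Write $N(\delta)=m([E-\delta,E])$, and let $J(\delta)$ be the integral in the statement. First, $N(\delta)\leq(2\delta)^jJ(\delta)$. So either estimate implies $N(\delta)\leq C\delta^\alpha$ for all $\delta>0$, and the first estimate implies the lower bound on $J$. For $K\geq1$, a dyadic decomposition then gives
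\begin{align*}
     J(\delta)&\leq\delta^{-j}N(K\delta)+\sum_{i\geq0}(2^iK\delta)^{-j}N(2^{i+1}K\delta)\\
     &\leq\delta^{-j}N(K\delta)+C'K^{\alpha-j}\delta^{\alpha-j}.
\end{align*}
Taking $K=1$ gives the upper bound on $J$. Taking $K$ large transfers a lower bound from $J$ to $N$.

Finally, if $m$ is supported in $[0,E]$, then
\begin{equation*}
     (1-1/n)^nN(E/n)\leq E^{-n}\int x^ndm(x)\leq\sum_{i\geq0}e^{-i}N\bigl((i+1)E/n\bigr).
\end{equation*}
Both bounds have order $n^{-\alpha}$ for large $n$.
\end{proof}

\end{document}
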